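\documentclass[12pt,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defns}{Definition}
\theoremstyle{remark}
\newtheorem*{rems}{Remark}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Hel}{Hel}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^3}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathsf N}
\newcommand{\cn}{\mathsf n}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ipd}[2]{\langle#1,#2\rangle}

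\title{Asymptotics for Zero Modes in Strong Fields\\ and the Linking of Field Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a magnetic field on $\R^3$ which extends smoothly to $\Sp$, and let $\lambda_B(x)$ be Arnold's asymptotic linking number of the field line through $x$ with the whole field. We prove that the Weyl-Dirac operators $\cD_{tB}$ satisfy
\[
\sum_{0\le t\le T}\dim\Ker\cD_{tB}=\frac{T^2}{8\pi^2}\int\abs{\lambda_B}+o(T^2)
\]
for almost every axisymmetric field, more generally for almost every field with a given circle of symmetries, and for every field of contact type. Without any symmetry the right hand side is an upper bound for each field obeying a weak resolvent estimate, and hence for almost every field. For such fields it is attained whenever $\lambda_B$ has one sign. An exceptional set is unavoidable: some axisymmetric fields have $\int\abs{\lambda_B}>0$ but no zero mode for any $t$.
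\end{abstract}

\section{Introduction}

To a smooth magnetic field $B$ on $\R^3$ (a closed $2$-form) and a potential $A$ with $dA=B$ one associates the Weyl-Dirac operator
\[
\cD_{B}=\sum_{j=1}^3\sigma_j(-i\nabla_j-A_j),
\]
where the $\sigma_j$ are the Pauli matrices. It is self-adjoint on $L^2(\R^3,\C^2)$, and a different choice of potential gives a unitarily equivalent operator. The non-zero elements of its kernel are the \emph{zero modes} of $B$.

Zero modes were discovered in work on the stability of Coulomb systems (\cite{FLL}, \cite{LY}). Many examples are known (\cite{AMN}, \cite{ES}), the fields which have them form a thin set (\cite{BE}, \cite{E1}), and the least field strength needed to produce one has recently been found (\cite{FL}, \cite{WZ}). It is much less clear how their existence and number are related to the geometry of the field, a question raised in \cite[Section 2.3]{Er}. A quantitative form of this question asks for the growth of
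\[
\cN_B(T)=\sum_{0\le t\le T}\dim\Ker\cD_{tB}\qquad\text{as }T\to+\infty.
\]
Elton and Ta \cite{ET} proved $\cN_B(T)\le C\norm{A}_{L^3}^3T^3$. For the Erd\H{o}s-Solovej fields, which are pulled back from a $2$-form $\beta$ on $\mathbb S^2$ by the Hopf map, Elton \cite{E2} proved
\begin{equation}\label{elton:eq}
\cN_B(T)=\frac{T^2}{8\pi^2}\,\Bigl\lvert\int_{\mathbb S^2}\beta\Bigr\rvert\int_{\mathbb S^2}\abs\beta+o(T^2)
\end{equation}
when $\int\beta\ne0$. His proof uses the description of the spectrum in \cite{ES}, which is special to these fields. For general fields the \emph{signed} count of zero modes, that is the spectral flow, was determined by Taubes \cite{Ta} (see also \cite{Sa}, and \cite{PSS} for singular fields on links). It gives only a lower bound for $\cN_B$, and \eqref{elton:eq} shows that this bound need not be sharp. Our aim is to identify the quantity which replaces the coefficient in \eqref{elton:eq} for a general field.

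\begin{defns}
Let $\cA$ be the Fr\'echet space of smooth real $1$-forms on the unit sphere $\Sp$. Let $\cB$ be the space of fields on $\R^3$ obtained from $dA$, $A\in\cA$, by stereographic projection. For a closed subgroup $G$ of $SO(4)$ let $\cA_G$ and $\cB_G$ be the subspaces of $G$-invariant elements.
\end{defns}

The space $\cB$ contains all smooth compactly supported fields and all Erd\H{o}s-Solovej fields. From now on we regard $B\in\cB$ as the divergence free vector field $\curl A$ on $\Sp$, with flow $\phi_s$. By Birkhoff's theorem
\[
\lambda_B(x)=\lim_{S\to\infty}\frac1S\int_0^S(A\cdot B)(\phi_s(x))\,ds
\]
exists almost everywhere and in $L^1$, and it does not depend on the choice of $A$. It is the asymptotic linking number of the field line through $x$ with the whole field (\cite{A}, \cite{V}). Set
\[
\Hel(B)=\int_{\Sp}\lambda_B=\int_{\Sp}A\cdot B,
\qquad
\Lambda(B)=\int_{\Sp}\abs{\lambda_B}.
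\]
The first of these is the helicity. The second is at least $\abs{\Hel(B)}$ and is invariant under all diffeomorphisms acting on the $2$-form $dA$ (see Lemma \ref{gauge:lem}). For an Erd\H{o}s-Solovej field the field lines are Hopf fibres, along each of which $\abs{\oint A}=\abs{\int\beta}$. Thus $\Lambda(B)=\abs{\int\beta}\int\abs\beta$, which is the coefficient in \eqref{elton:eq}.

Two further notions are needed. We write $D_t$ for the Dirac operator on $\Sp$ with potential $tA$; its kernel has the same dimension as that of $\cD_{tB}$.

\begin{defns}
A field $B\in\cB$ is \emph{tame} if, for each $\epsilon>0$ and all sufficiently large $T$, the interval $[T,T+\epsilon\sqrt T]$ contains a point $t$ with $\norm{D_t^{-1}}\le\exp(\epsilon t^{1/6})$.
\end{defns}

The phrase \emph{almost every} is used in the sense of prevalence \cite{HSY}. A Borel subset of a Fr\'echet space is \emph{shy} if some compactly supported probability measure gives measure $0$ to all of its translates. Countable unions of shy sets are shy, shy sets have empty interior, and in finite dimensions they are the Lebesgue null sets. A property holds for almost every field in $\cB_G$ if it holds for the fields of all $A\in\cA_G$ outside a shy set.

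\begin{thm}\label{main:thm}
The formula
\begin{equation}\label{law:eq}
\cN_B(T)=\frac{\Lambda(B)}{8\pi^2}\,T^2+o(T^2)\qquad\text{as }T\to+\infty
\end{equation}
holds
\begin{enumerate}
\item[(i)] for almost every $B\in\cB_G$, where $G$ is any circle subgroup of $SO(4)$;
\item[(ii)] for every $B\in\cB$ of contact type, that is, having a potential for which $A\cdot B$ vanishes nowhere on $\Sp$;
\item[(iii)] for every tame $B\in\cB$ for which $\lambda_B$ does not take both signs.
\end{enumerate}
\end{thm}

Case (i) includes the axisymmetric fields on $\R^3$. It also includes the fields invariant under the Hopf action, among which the Erd\H{o}s-Solovej fields are the special ones parallel to the fibres. No sign condition is imposed on $\lambda_B$ in (i). The fields in (ii) form an open subset of $\cB$, while (iii) covers every tame field with an ergodic flow. One half of \eqref{law:eq} needs neither symmetry nor a sign condition.

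\begin{thm}\label{general:thm}
Almost every $B\in\cB$ is tame, and every tame $B$ satisfies
\[
\frac{\abs{\Hel(B)}}{8\pi^2}\le\liminf_{T\to\infty}\frac{\cN_B(T)}{T^2}\le\limsup_{T\to\infty}\frac{\cN_B(T)}{T^2}\le\frac{\Lambda(B)}{8\pi^2}.
\]
\end{thm}

The first inequality is Taubes's and holds for all fields; the new one is the last. It can fail only if $D_t$ has an eigenvalue of size $\exp(-cT^{1/6})$ for \emph{all} $t\in[T,T+c\sqrt T]$, along a sequence $T\to\infty$. The next result shows that ``almost every'' cannot be removed from Theorem \ref{main:thm}(i).

\begin{thm}\label{mirror:thm}
Let $\cA_*\subset\cA$ consist of the potentials invariant under rotations about the $x_3$-axis and under reflection in the plane $x_3=0$. Almost every $A\in\cA_*$ has $\cN_B(T)=0$ for all $T$, while $\Lambda(B)>0$ on a non-empty open subset of $\cA_*$. In particular \eqref{law:eq} fails for some axisymmetric fields.
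\end{thm}

Other symmetric fields without zero modes at any coupling are discussed in \cite{M}. Two questions are not settled here. We do not know whether \eqref{law:eq} holds for almost every $B\in\cB$ when there is no symmetry and $\lambda_B$ takes both signs. Nor do we know whether a field in $\cB$ which is not tame can have more than quadratic growth.

Formula \eqref{law:eq} has a simple interpretation. In a strong field the low lying states are attached to field lines, with density $t\abs B/2\pi$ per unit of transverse area. A closed line sends an eigenvalue through $0$ each time $t\oint A$ changes by $2\pi$, in a direction given by the sign of $\lambda_B$. The spectral flow subtracts the two kinds of crossing, while $\cN_B$ adds them.

For the upper bound we regard the couplings as eigenvalues of a non-self-adjoint operator and apply Weyl's inequality, as in \cite{E2}. Here the inequality is used in logarithmic form and on windows of length comparable to $\sqrt t$, where the singular values can be estimated for an arbitrary field. The resulting bound depends on the gauge, and optimising the gauge produces $\Lambda(B)$. A similar averaging along a flow is used by Sj\"ostrand \cite{Sj} for damped waves. For the lower bound we localise the smoothed spectral flow of \cite{Ta} to flux tubes and show that opposite crossings almost never collide. The probabilistic input is an estimate in the manner of Wegner \cite{We}, derived from the Lichnerowicz formula.

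Section \ref{S3:sec} collects facts about Dirac operators on $\Sp$, with some proofs postponed to Section \ref{est:sec}. In Section \ref{red:sec} Theorems \ref{main:thm} and \ref{general:thm} are reduced to three statements, which are proved in Sections \ref{low:sec}, \ref{up:sec} and \ref{rand:sec}. Theorem \ref{mirror:thm} is proved in Section \ref{mirror:sec}.

\subsubsection*{Notation}

Vectors and $1$-forms on $\Sp$ are identified, and integrals without a domain are taken over $\Sp$. Eigenvalues are counted with multiplicity, and $\log_+=\max\{\log,0\}$. Positive constants $C$ and $c$ may depend on the field and on any fixed auxiliary choices, but not on $t$ or $T$.

\section{Dirac operators on $\Sp$}\label{S3:sec}

Clifford multiplication $\sigma$ on the spinor bundle of $\Sp$ is normalised by $\sigma(X)\sigma(Y)=X\cdot Y+i\sigma(X\times Y)$. Let $\nabla$ be the spin connection and $D_0$ the Dirac operator, and put $D_A=D_0-\sigma(A)$. When $A$ is fixed we write
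\[
V=\sigma(A),\qquad D_t=D_0-tV,\qquad\nabla^t=\nabla-itA.
\]
The scalar curvature is $6$, so the Lichnerowicz formula reads
\begin{equation}\label{lich:eq}
\norm{D_t\psi}^2=\norm{\nabla^t\psi}^2+\tfrac32\norm\psi^2-t\ipd\psi{\sigma(B)\psi}.
\end{equation}
In particular $D_0$ is invertible and, for $t\ge1$,
\begin{equation}\label{grad:eq}
\norm{\nabla^t\psi}\le\norm{D_t\psi}+C\sqrt t\,\norm\psi.
\end{equation}
Since $D_0^{-1}V$ is compact, the values of $t$ with $\Ker D_t\neq0$ form a discrete set. The eigenvalues of $D_t$ can be arranged in real-analytic branches, with derivatives $-\ipd\psi{V\psi}$ for suitable normalised eigenfunctions $\psi$ (see \cite{K}).

With $\Omega=2/(1+\abs x^2)$, conformal covariance gives $\cD_{tB}(\Omega\psi)=\Omega^2D_t\psi$ (see \cite{ES}). If $D_t\psi=0$ then $\Omega\psi\in L^2(\R^3)$. Conversely, if $\Omega\psi$ is a zero mode then $\psi\in L^2(\Sp)$, and $D_t\psi$ is an element of $H^{-1}$ supported at one point, so it vanishes. Hence $\dim\Ker\cD_{tB}=\dim\Ker D_t$.

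The following is \cite[Theorem 2]{Ta} in our normalisation.

\begin{thm}\label{taubes:thm}
There is $p<2$ such that, whenever $D_T$ is invertible, the spectral flow of $(D_t)_{0\le t\le T}$ has modulus $\abs{\Hel(B)}\,T^2/8\pi^2+O(T^p)$.
\end{thm}

Let $\cn_t(u)$ be the number of eigenvalues of $D_t$ in $[-u,u]$, and let $Q=\abs B-\sigma(B)$. This non-negative matrix measures the failure of the spin to point along $B$. The next estimates are of a standard kind; proofs are given in Section \ref{est:sec}.

\begin{lem}\label{est:lem}
Let $A\in\cA$.
\begin{enumerate}
\item[(i)] For each $\epsilon>0$ and all large $t$ we have $Q\le2t^{-1}D_t^2+\epsilon$.
\item[(ii)] If $t\ge1$ and $u\ge t^{1/3}$ then $\cn_t(u)\le C(tu+u^3)$.
\item[(iii)] For smooth $W\ge0$ the number $\mathsf m_t(W)$ of negative eigenvalues of $t^{-1}D_t^2-W$ satisfies
\[
\limsup_{t\to\infty}t^{-3/2}\,\mathsf m_t(W)\le\frac1{2\pi^2}\int\bigl(\abs BW^{1/2}+W^{3/2}\bigr).
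\]
\item[(iv)] For $f\in C(\Sp)$ and even $g\in C_c(\R)$,
\[
\lim_{t\to\infty}t^{-3/2}\Tr\bigl(fV\,g(D_t/\sqrt t)\bigr)=\frac1{4\pi^2}\int_\R g\;\int f\,A\cdot B.
\]
\end{enumerate}
\end{lem}

\section{Reduction to three statements}\label{red:sec}

We begin with a description of $\Lambda$ which does not refer to the flow.

\begin{lem}\label{gauge:lem}
$\Lambda(B)=\inf\bigl\{\int\abs{(A+d\varphi)\cdot B}:\varphi\in C^\infty(\Sp)\bigr\}$.
\end{lem}

\begin{proof}
Time averaging contracts $L^1$ and sends $(A+d\varphi)\cdot B$ to $\lambda_B$, so $\Lambda(B)$ is at most the infimum. Conversely let $f=A\cdot B$ and $\varphi_S=\int_0^S(1-s/S)\,f\circ\phi_s\,ds$. An integration by parts gives $(A+d\varphi_S)\cdot B=S^{-1}\int_0^Sf\circ\phi_s\,ds$, which tends to $\lambda_B$ in $L^1$.
\end{proof}

The first of the three statements is an upper bound in a fixed gauge.

\begin{thm}\label{up:thm}
If $B$ is tame then $\limsup_{T\to\infty}T^{-2}\cN_B(T)\le\frac1{8\pi^2}\int\abs{A\cdot B}$ for every potential $A\in\cA$ of $B$.
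\end{thm}

The lower bound requires that distant parts of the field do not produce near-zero modes at the same coupling.

\begin{defns}
A compact set $K\subset\Sp$ is \emph{resonant at $t$} if some smooth spinor supported in $K$ satisfies $\norm{D_t\psi}<e^{-\sqrt t}\norm\psi$. A potential $A\in\cA_G$ is \emph{$G$-separated} if, for any two disjoint compact $G$-invariant sets, the set of $t>0$ at which both are resonant is bounded.
\end{defns}

When $G$ is a circle let $X$ be its generating Killing field, with period $2\pi$. The \emph{flux function} of $A\in\cA_G$ is $\Psi=A\cdot X$.

\begin{thm}\label{low:thm}
Let $G$ be a circle. If $A\in\cA_G$ is $G$-separated and $d\Psi\ne0$ almost everywhere then $\liminf_{T\to\infty}T^{-2}\cN_B(T)\ge\Lambda(B)/8\pi^2$.
\end{thm}

\begin{thm}\label{rand:thm}
Let $G$ be trivial or a circle. Almost every $A\in\cA_G$ has a tame field. If $G$ is a circle then, in addition, almost every $A\in\cA_G$ is $G$-separated and has $d\Psi\ne0$ almost everywhere.
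\end{thm}

\begin{proof}[Proof of Theorems \ref{main:thm} and \ref{general:thm}]
The modulus of the spectral flow is at most $\cN_B(T)$. So Theorem \ref{general:thm} follows from Theorems \ref{taubes:thm}, \ref{up:thm} and \ref{rand:thm} and Lemma \ref{gauge:lem}. It implies Theorem \ref{main:thm}(iii), where $\Lambda(B)=\abs{\Hel(B)}$. Theorem \ref{main:thm}(i) follows from the upper bound together with Theorems \ref{low:thm} and \ref{rand:thm}.

For (ii) suppose $\pm A\cdot B>0$ on $\Sp$. The least eigenvalue of the matrix $\pm V+MQ$ is $M\abs B-\abs{MB\mp A}$. As $B$ has no zeros this converges uniformly to $\pm A\cdot B/\abs B$ as $M\to\infty$. Hence $\pm V\ge c-MQ$ for some $c,M>0$. By Lemma \ref{est:lem}(i), $\pm V$ is then positive definite on $\Ker D_t$ for all large $t$. So from some point on all eigenvalue branches cross $0$ transversally and in the same direction, and $\cN_B(T)$ differs from the modulus of the spectral flow by a bounded amount. Since $\Lambda(B)=\abs{\Hel(B)}$ and $\cN_B$ is monotone, Theorem \ref{taubes:thm} completes the proof.
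\end{proof}

\begin{rems}
In case (ii) the remainder is therefore $O(T^p)$ with $p<2$. For metrics adapted to a contact form, the crossings were studied in detail by Tsai \cite{Ts}.
\end{rems}

\section{The lower bound}\label{low:sec}

In this section $G$ is a circle and $A\in\cA_G$. Invariance of $A$ gives $\nabla\Psi=X\times B$, so $\Psi$ is constant along field lines. The Lie derivative of spinors along $X$ defines a self-adjoint operator $L$, equal to $-i\nabla_X$ plus a smooth endomorphism. It commutes with $D_t$, with $V$ and with $G$-invariant functions. Its eigenvalues $m$ lie in $\frac12\Z$; let $\cH_m$ be the corresponding eigenspace and $\Tr_m$ the trace on it. Since $L-t\Psi+i\nabla^t_X$ is bounded independently of $t$, \eqref{grad:eq} gives
\begin{equation}\label{L:eq}
\norm{(m-t\Psi)\psi}\le C\bigl(\norm{D_t\psi}+\sqrt t\,\norm\psi\bigr),\qquad\psi\in\cH_m,\ t\ge1.
\end{equation}

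Fix a compact set $I\subset\R$ and a smooth function $\varphi:\R\to[0,1]$ supported in the interior of $I$. Suppose $\Psi^{-1}(I)$ is the union of two disjoint compact $G$-invariant sets $K_+$ and $K_-$. Choose smooth $G$-invariant functions $\chi_\pm:\Sp\to[0,1]$ with disjoint supports and with $\chi_\pm=1$ on $K_\pm$. Put $\chi=\chi_+-\chi_-$.

\begin{lem}\label{agmon:lem}
There is $c>0$ such that the following holds for large $t$. If $m/t\in\supp\varphi$ and $\psi\in\cH_m$ is a normalised eigenfunction of $D_t$ with eigenvalue $\abs\mu\le t^{2/3}$, then
\[
\norm{[D_t,\chi_+]\psi}+\norm{[D_t,\chi_-]\psi}+\norm{(1-\chi_+-\chi_-)\psi}\le e^{-ct}.
\]
\end{lem}

\begin{proof}
Let $2d$ be the distance from $\supp\varphi$ to $\R\setminus I$. Choose a smooth $\zeta:\R\to[0,1]$ which is $0$ within distance $d$ of $\supp\varphi$ and is $1$ outside $I$. For $\kappa>0$ put $u=e^{\kappa t\zeta(\Psi)}\psi\in\cH_m$. Then $\norm{D_tu}\le(t^{2/3}+C\kappa t)\norm u$. So \eqref{L:eq} gives $\norm{(m/t-\Psi)u}\le\frac12d\norm u$ when $\kappa$ is small and $t$ is large.

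Where $\zeta(\Psi)\ne0$ we have $\abs{m/t-\Psi}\ge d$, so the norm of $u$ on this set is at most $\frac12\norm u$. Elsewhere $u=\psi$. Hence $\norm u\le2$, and the norm of $\psi$ outside $\Psi^{-1}(I)$ is at most $2e^{-\kappa t}$. Finally $[D_t,\chi_\pm]=-i\sigma(d\chi_\pm)$ and $1-\chi_+-\chi_-$ vanish on $\Psi^{-1}(I)$.
\end{proof}

\begin{prop}\label{low:prop}
If $A$ is $G$-separated then
\[
\liminf_{T\to\infty}\frac{\cN_B(T)}{T^2}\ge\frac1{8\pi^2}\int\chi\,\varphi(\Psi)\,A\cdot B.
\]
\end{prop}

\begin{proof}
Let $\Theta$ be a smooth odd non-decreasing function equal to $\frac12$ on $[1,\infty)$. For $r>0$ set $\Theta_r(\mu)=\Theta(\mu/r)$ and $g_r=\Theta_r'$, and define
\[
Z(r)=\sum_m\int_{T^{3/4}}^T\varphi(m/t)\,\Tr_m\bigl(\chi V\,g_r(D_t)\bigr)\,dt.
\]
We compare the scales $r=\sqrt T$ and $r=\delta:=\exp(-T^{2/3})$. On the range of integration $\sqrt T\le t^{2/3}$, so Lemma \ref{agmon:lem} applies to all the eigenfunctions involved. Also $e^{-ct}$ is smaller than any fixed power of $\delta$ when $T$ is large, and $\cn_t(\sqrt T)\le CT^{3/2}$ by Lemma \ref{est:lem}(ii).

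\smallskip
\emph{Step 1: the value of $Z(\sqrt T)$.}
By \eqref{L:eq} each normalised eigenfunction $\psi\in\cH_m$ with $\abs\mu\le\sqrt T$ satisfies $\norm{(\varphi(m/t)-\varphi(\Psi))\psi}\le CT^{-1/4}$. Therefore
\[
Z(\sqrt T)=\int_{T^{3/4}}^T\Tr\bigl(\chi\,\varphi(\Psi)\,V\,g_{\sqrt T}(D_t)\bigr)\,dt+O(T^{7/4}).
\]
Put $t=\theta T$. The integrand divided by $T$ is bounded, and by Lemma \ref{est:lem}(iv) it tends to $\frac\theta{4\pi^2}\int\chi\varphi(\Psi)A\cdot B$ for each $\theta\in(0,1]$. By dominated convergence
\begin{equation}\label{Z1:eq}
Z(\sqrt T)=\frac{T^2}{8\pi^2}\int\chi\,\varphi(\Psi)\,A\cdot B+o(T^2).
\end{equation}

\smallskip
\emph{Step 2: change of scale.}
The function $\Gamma=\Theta_\delta-\Theta_{\sqrt T}$ is supported in $[-\sqrt T,\sqrt T]$, with $\abs\Gamma\le1$ and $\abs{\Gamma''}\le C\delta^{-2}$. Take matrix elements in an orthonormal eigenbasis of $D_t$ in $\cH_m$, with eigenvalues $\mu_j$. First order perturbation theory gives
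\[
\frac d{dt}\Tr_m\bigl(\chi\,\Gamma(D_t)\bigr)=-\sum_{j,k}\chi_{kj}V_{jk}\,\frac{\Gamma(\mu_j)-\Gamma(\mu_k)}{\mu_j-\mu_k},
\]
where the quotient is $\Gamma'(\mu_k)$ if $\mu_j=\mu_k$. The quotient differs from $\Gamma'(\mu_k)$ by at most $C\delta^{-2}\abs{\mu_j-\mu_k}$, and both vanish unless $\mu_j$ or $\mu_k$ lies in $[-\sqrt T,\sqrt T]$. Moreover $(\mu_k-\mu_j)\chi_{kj}=[D_t,\chi]_{kj}$. By Lemma \ref{agmon:lem} and the Cauchy-Schwarz inequality,
\[
\sum_m\varphi(m/t)\,\Bigl\lvert\frac d{dt}\Tr_m\bigl(\chi\,\Gamma(D_t)\bigr)+\Tr_m\bigl(\chi V\,\Gamma'(D_t)\bigr)\Bigr\rvert\le C\delta^{-2}e^{-ct}\,T^{3/2}.
\]
Now integrate by parts in $t$. We have $\abs{\partial_t\varphi(m/t)}\le C/t$ and $\sum_m\abs{\Tr_m(\chi\Gamma(D_t))}\le CT^{3/2}$, so
\begin{equation}\label{Z2:eq}
Z(\delta)-Z(\sqrt T)=O(T^{3/2}\log T).
\end{equation}

\smallskip
\emph{Step 3: comparison of $Z(\delta)$ with $\cN_B(T)$.}
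Let $U_m$ be the relatively open set of $t\in[T^{3/4},T]$ for which $\varphi(m/t)>0$ and $D_t$ has an eigenvalue in $(-2\delta,2\delta)$ on $\cH_m$. Let $t\in U_m$ and let $\psi\in\cH_m$ be any normalised eigenfunction for such an eigenvalue. Lemma \ref{agmon:lem} gives
\[
\norm{D_t\chi_\pm\psi}\le2\delta\norm{\chi_\pm\psi}+e^{-ct}.
\]
So $\supp\chi_\pm$ is resonant at $t$ whenever $\norm{\chi_\pm\psi}\ge e^{-ct/2}$. This inequality holds for at least one sign. Since $A$ is $G$-separated and $T$ is large, exactly one of the two supports is resonant; call its sign $\varsigma(t)$. Resonance is an open condition on $t$, so $\varsigma$ is locally constant on $U_m$. For every $\psi$ as above, $\norm{(\chi-\varsigma(t))\psi}\le3e^{-ct/2}$. Consequently
\[
Z(\delta)=\sum_m\int_{U_m}\varphi(m/t)\,\varsigma(t)\Tr_m\bigl(V\,g_\delta(D_t)\bigr)\,dt+o(1).
\]

The function $S=\Theta_\delta-\frac12\sgn$ is supported in $[-\delta,\delta]$. Put $\eta_m(t)=\varsigma(t)\Tr_mS(D_t)$ on $U_m$, and $\eta_m(t)=0$ elsewhere. On the set where $\varphi(m/t)>0$ the function $\eta_m$ is smooth, except at the finitely many $t$ where $D_t$ has a kernel in $\cH_m$. At such a point its jump is at most the dimension of that kernel. Away from these points $\eta_m'=-\varsigma\Tr_m(Vg_\delta(D_t))$ on $U_m$, and $\eta_m'=0$ off $U_m$. Also $\sum_m\abs{\eta_m(t)}\le\cn_t(1)\le CT^{4/3}$. Another integration by parts therefore gives
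\[
Z(\delta)\le\cN_B(T)+O(T^{4/3}\log T).
\]
Together with \eqref{Z1:eq} and \eqref{Z2:eq} this proves the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{low:thm}]
The regular values of $\Psi$ form an open set. Its preimage has full measure, by Sard's theorem and the assumption that $d\Psi\ne0$ almost everywhere. On a component of a regular level set, $X$ and $B$ are commuting and linearly independent tangent fields. So the component is a torus, and the flow of $B$ induces a periodic flow on its circle of $G$-orbits. Since $A\cdot B$ is $G$-invariant, $\lambda_B$ is constant on the torus. It equals the mean of $A\cdot B$ for the invariant measure $dS/\abs{\nabla\Psi}$. Hence $\lambda_B$ is continuous on the preimage of the regular values.

Given $\epsilon>0$, choose a finite disjoint union $I$ of compact intervals of regular values with two properties: the complement of $\Psi^{-1}(I)$ has measure less than $\epsilon$, and $\lambda_B$ oscillates by less than $\epsilon$ on each component of $\Psi^{-1}(I)$. Let $K_+$ be the union of the components on which $\lambda_B$ is somewhere positive, and $K_-$ the union of the rest. The function $\chi\varphi(\Psi)$ is constant along field lines, so
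\[
\int\chi\,\varphi(\Psi)\,A\cdot B=\int\chi\,\varphi(\Psi)\,\lambda_B.
\]
If $\varphi$ is close enough to the indicator function of $I$, this is at least $\Lambda(B)-C\epsilon$, with $C$ depending only on $A$. Now apply Proposition \ref{low:prop} and let $\epsilon\to0$.
\end{proof}

\section{The upper bound}\label{up:sec}

Let $A\in\cA$ and write $H=D_t/\sqrt t$. We first replace the matrix $V$ by scalar functions.

\begin{lem}\label{form:lem}
Given $\epsilon>0$ there are smooth positive functions $a_\pm$ and a constant $C_1>0$ such that
\[
\int(a_++a_-)\abs B\le\int\abs{A\cdot B}+\epsilon
\]
and, for all large $t$, $\pm V\le a_\pm+C_1\abs H$.
\end{lem}

\begin{proof}
The largest eigenvalue of the matrix $\pm V-MQ$ is $q_\pm=\abs{MB\pm A}-M\abs B$. We have $\abs{q_\pm}\le\abs A$, and $q_\pm\abs B\to\pm A\cdot B$ pointwise as $M\to\infty$. So we can fix $M$, a number $\eta>0$ and smooth functions $a_\pm\ge\max\{q_\pm,0\}+\eta$ which satisfy the integral bound.

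For any $\epsilon'>0$, Lemma \ref{est:lem}(i) gives $Q\le(\sqrt2\abs H+\epsilon')^2$ for large $t$. The square root is operator monotone, so
\[
Q\le\norm Q^{1/2}Q^{1/2}\le\norm Q^{1/2}\bigl(\sqrt2\abs H+\epsilon'\bigr).
\]
Choose $\epsilon'$ with $M\norm Q^{1/2}\epsilon'\le\eta$ and use $\pm V\le q_\pm+MQ$.
\end{proof}

For a compact operator $K$ with eigenvalues $z_j$ and singular values $s_j$, Weyl's inequalities $\prod_{j\le n}\abs{z_j}\le\prod_{j\le n}s_j$ (see \cite{W}) imply
\begin{equation}\label{weyl:eq}
\sum_j\log_+(\rho\abs{z_j})\le\sum_j\log_+(\rho s_j),\qquad\rho>0.
\end{equation}
When $D_t$ is invertible we measure the zero modes near $t$ by
\[
J_\rho(t)=\sum_{t'\in\R}\dim\Ker D_{t'}\;\log_+\frac{\rho\sqrt t}{\abs{t'-t}}.
\]
If $B$ is tame, a diagonal argument gives an increasing sequence $t_i\to\infty$ with
\begin{equation}\label{seq:eq}
t_{i+1}-t_i=o(t_i^{1/2})\qquad\text{and}\qquad\log_+\norm{D_{t_i}^{-1}}=o(t_i^{1/6}).
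\end{equation}

\begin{prop}\label{jensen:prop}
Assume \eqref{seq:eq} and let $\epsilon>0$. There is a constant $C_2$ such that, for all sufficiently small $\rho>0$,
\[
\limsup_{i\to\infty}t_i^{-3/2}J_\rho(t_i)\le\frac\rho{2\pi^2}\Bigl(\int\abs{A\cdot B}+\epsilon\Bigr)+C_2\rho^2.
\]
\end{prop}

\begin{proof}
Let $t=t_i$ be large. If $D_{t'}\psi=0$ then $H^{-1}V\psi=\sqrt t\,(t'-t)^{-1}\psi$. The operator $H^{-1}V$ has the same non-zero eigenvalues as $S\sgn(H)$, where
\[
S=\abs H^{-1/2}V\abs H^{-1/2}.
\]
The singular values of $S\sgn(H)$ are the moduli of the eigenvalues of $S$. By Lemma \ref{form:lem} and the min-max principle, the $j$th positive eigenvalue of $\pm S$ is at most $\kappa_j^\pm+C_1$. Here $\kappa_j^\pm$ is the $j$th eigenvalue of $\abs H^{-1/2}a_\pm\abs H^{-1/2}$, or equivalently of $a_\pm\abs H^{-1}$.

Take $\rho\le1/(2C_1)$ and put $\rho'=\rho/(1-C_1\rho)$. For $\kappa\ge0$ we have $\log_+(\rho(\kappa+C_1))\le\log_+(\rho'\kappa)$. Applying \eqref{weyl:eq} to $S\sgn(H)$, and then to $a_\pm\abs H^{-1}$, we obtain
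\[
J_\rho(t)\le\sum_\pm\sum_j\log_+(\rho'\kappa_j^\pm)\le\sum_\pm\sum_j\log_+\bigl(\rho's_j(a_\pm\abs H^{-1})\bigr).
\]
The number of singular values of $a_\pm\abs H^{-1}$ exceeding $1/u$ is the number of negative eigenvalues of $H^2-u^2a_\pm^2$. Hence
\begin{equation}\label{J:eq}
J_\rho(t)\le\sum_\pm\int_0^{\rho'}\mathsf m_t(u^2a_\pm^2)\,\frac{du}u.
\end{equation}

Let $\alpha$ be an upper bound for $a_\pm$, so that $\mathsf m_t(u^2a_\pm^2)\le\cn_t(\alpha u\sqrt t)$. The range $u\le t^{-1/6}/\alpha$ contributes to each integral in \eqref{J:eq} at most
\[
\int_0^{t^{1/3}}\cn_t(v)\,\frac{dv}v\le\cn_t(t^{1/3})\,\log_+\bigl(t^{1/3}\norm{D_t^{-1}}\bigr).
\]
This is $o(t^{3/2})$ by Lemma \ref{est:lem}(ii) and \eqref{seq:eq}. On the remaining range Lemma \ref{est:lem}(ii) shows that $t^{-3/2}\mathsf m_t(u^2a_\pm^2)/u$ is bounded. Fatou's lemma and Lemma \ref{est:lem}(iii) now give
\[
\limsup_{i\to\infty}t_i^{-3/2}J_\rho(t_i)\le\frac1{2\pi^2}\sum_\pm\Bigl(\rho'\int a_\pm\abs B+\frac{\rho'^3}3\int a_\pm^3\Bigr).
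\]
Since $\rho'\le\rho+2C_1\rho^2$ the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{up:thm}]
Fix $\epsilon$ and $\rho$ as in Proposition \ref{jensen:prop}, and put $w_i=(t_{i+1}-t_i)/\sqrt{t_i}$. For large $t'$ the points $(t_i-t')/\sqrt{t'}$ form a partition of $[-2\rho,2\rho]$ whose mesh tends to $0$ as $t'\to\infty$. Since $\int_\R\log_+(\rho/\abs v)\,dv=2\rho$, comparison with Riemann sums of continuous minorants gives
\[
\sum_iw_i\log_+\frac{\rho\sqrt{t_i}}{\abs{t'-t_i}}\ge2\rho-o(1)\qquad\text{as }t'\to\infty,\ t'\notin\{t_i\}.
\]
Multiply by $\dim\Ker D_{t'}$ and sum over $t'\in[0,T]$. Only indices with $t_i\le T+O(\sqrt T)$ occur, and over these $\sum w_it_i^{3/2}=\frac12T^2+o(T^2)$. Proposition \ref{jensen:prop} therefore yields
\[
2\rho\,\limsup_{T\to\infty}\frac{\cN_B(T)}{T^2}\le\frac\rho{4\pi^2}\Bigl(\int\abs{A\cdot B}+\epsilon\Bigr)+\tfrac12C_2\rho^2.
\]
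Divide by $2\rho$, let $\rho\to0$ and then let $\epsilon\to0$.
\end{proof}

\begin{rems}
Every Erd\H{o}s-Solovej field with non-zero flux is tame, so Theorem \ref{general:thm} contains the upper bound in \eqref{elton:eq}. To see this normalise $\int\beta=2\pi$ and take $t=k-\frac12+\epsilon$, with $k$ a large integer and $\epsilon>0$ small. By \cite[Theorem 3.1]{E2}, any eigenvalue of $D_t$ of modulus less than $\epsilon$ has the form $-\frac12+(4\lambda^2+(\frac12-\epsilon)^2)^{1/2}$. Here $\lambda$ is one of $O(k^2)$ eigenvalues of an operator on $\mathbb S^2$, and these are uniformly Lipschitz in $t$. Choose $\sqrt\epsilon\in[k^{-5},2k^{-5}]$ at distance at least $ck^{-7}$ from the values of $2\abs\lambda$ at $t=k-\frac12$. Then $\norm{D_t^{-1}}=O(k^{12})$.
\end{rems}

\section{Random perturbations}\label{rand:sec}

Let $G$ be trivial or a circle. Let $e_1,e_2,\dots$ be an orthonormal basis for the $G$-invariant $1$-forms consisting of eigenforms of the Hodge Laplacian, in order of increasing eigenvalue. The eigenvalues lie between two positive powers of $j$, up to constants. So each $C^k$ norm of $e_j$ grows at most polynomially, and the coefficients of a form in $\cA_G$ decay faster than any power of $j$, uniformly on bounded sets. Put
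\[
\omega=\sum_je^{-j}\xi_j\,e_j,
\]
where the $\xi_j$ are independent and uniformly distributed on $[-1,1]$. The law of $\omega$ has compact support in $\cA_G$.

The idea of the next lemma is that, by \eqref{lich:eq}, adding a small multiple of $B$ to the potential moves all small eigenvalues in the same direction.

\begin{lem}\label{wegner:lem}
For each $A\in\cA_G$ there is $t_0$ such that, for $t\ge t_0$ and $0<\delta\le\frac12$,
\[
\mathbb P\bigl(D_{t(A+\omega)}\text{ has an eigenvalue in }[-\delta,\delta]\bigr)\le\delta\exp(t^{1/10}).
\]
\end{lem}

\begin{proof}
Write $D=D_{t(A+\omega)}$ and $B_\omega=\curl(A+\omega)=\sum_jb_je_j$. Put
\[
p=\lfloor t^{1/20}\rfloor,\qquad Y=\sum_{j\le p}b_je_j.
\]
For large $t$ we have $\norm{B_\omega-Y}_{L^\infty}\le1/(4t)$, uniformly in $\omega$. If $\psi$ is a normalised eigenfunction of $D$ with eigenvalue in $[-1,1]$, then \eqref{lich:eq} gives $t\ipd\psi{\sigma(B_\omega)\psi}\ge\frac12$. Hence
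\begin{equation}\label{mono:eq}
t\ipd\psi{\sigma(Y)\psi}\ge\tfrac14.
\end{equation}

Choose a smooth function $\Gamma$ supported in $[-2,2]$ with $\abs\Gamma\le C\delta$, such that $\Gamma'=1$ on $[-\delta,\delta]$, $\Gamma'\ge0$ on $[-1,1]$ and $\abs{\Gamma'}\le C\delta$ outside $[-1,1]$. Since $\norm{D-D_0}\le Ct$, the operator $D$ has at most $Ct^3$ eigenvalues in $[-2,2]$. So $f=\Tr\Gamma(D)$ satisfies $\abs f\le C\delta t^3$. Also
\[
\frac{\partial f}{\partial\xi_j}=-te^{-j}\Tr\bigl(\sigma(e_j)\Gamma'(D)\bigr).
\]
If $n$ is the number of eigenvalues of $D$ in $[-\delta,\delta]$, then \eqref{mono:eq} gives
\[
-\sum_{j\le p}e^jb_j\frac{\partial f}{\partial\xi_j}=t\Tr\bigl(\sigma(Y)\Gamma'(D)\bigr)\ge\tfrac14n-C\delta t^4.
\]
The quantities $b_j$ and $\partial b_j/\partial\xi_j$ are uniformly bounded. Integration by parts in $\xi_j$ therefore shows that $\abs{\mathbb E(b_j\,\partial f/\partial\xi_j)}\le C\delta t^3$. Thus $\mathbb E\,n\le C\delta t^4pe^p$, which is at most $\delta\exp(t^{1/10})$ for large $t$.
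\end{proof}

\begin{proof}[Proof of Theorem \ref{rand:thm}]
Apply Lemma \ref{wegner:lem} at the integers $t=k$, with $\delta=\exp(-k^{1/8})$. By the Borel-Cantelli lemma, for each $A$ we almost surely have $\norm{D_{k(A+\omega)}^{-1}}\le\exp(k^{1/8})$ for all large $k$. This is a Borel condition on the potential and it implies tameness. So the fields which are not tame lie in a shy set.

Now let $G$ be a circle, and let $K_1$ and $K_2$ be disjoint compact invariant sets. Choose smooth invariant functions $\chi_1$ and $\chi_2$ with disjoint supports and with $\chi_i=1$ on $K_i$. Let $\omega_1$ and $\omega_2$ be independent copies of $\omega$. Fix $A$ and consider the potential
\[
A+\chi_1\omega_1+\chi_2\omega_2,
\]
which agrees with $A+\omega_i$ on $K_i$. Suppose that both sets are resonant for it at some $t\in[k,k+1]$, and put $\delta=e^{-\sqrt k}$. Then $D_{t(A+\omega_1)}$ and $D_{t(A+\omega_2)}$ each have an eigenvalue in $[-\delta,\delta]$. At the nearest point of a grid of spacing $\delta$ in $[k,k+1]$, they each have an eigenvalue in $[-C\delta,C\delta]$. By independence and Lemma \ref{wegner:lem}, the probability of this is at most
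\[
C\delta^{-1}\cdot\delta^2\exp\bigl(2(k+1)^{1/10}\bigr),
\]
which is summable in $k$. For each $k$, simultaneous resonance at some $t\in[k,k+1]$ is an open condition on the potential. So the potentials for which $K_1$ and $K_2$ are simultaneously resonant at arbitrarily large $t$ form a shy set. Any pair of disjoint compact invariant sets is contained in a disjoint pair built from finite unions of sets $G\overline U$, with $U$ in a fixed countable base. Hence almost every $A$ is $G$-separated.

Finally choose $A_1\in\cA_G$ whose flux function $\Psi_1$ is real-analytic and not constant; a suitable invariant polynomial multiple of $X$ will do. Then $d\Psi_1\ne0$ almost everywhere. For $s\in\R$ the sets $\{d\Psi+s\,d\Psi_1=0,\ d\Psi_1\neq0\}$ are pairwise disjoint, so all but countably many are null. Lebesgue measure on the segment $\{sA_1:0\le s\le1\}$ now shows that the potentials whose flux function has a critical set of positive measure form a shy set.
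\end{proof}

\section{Mirror symmetric fields}\label{mirror:sec}

Here $G$ is the group of rotations about the $x_3$-axis and $R$ is the reflection in $x_3=0$; both act isometrically on $\Sp$. The formula $(P\psi)(x)=\sigma_3\psi(Rx)$ defines a unitary involution which commutes with $L$. It anticommutes with $D_0$, and with $\sigma(A)$ for $A\in\cA_*$. Write $\cH_m^\pm$ for the $\pm1$ eigenspaces of $P$ in $\cH_m$. Then $D_A$ maps $\cH_m^+$ to $\cH_m^-$, and this map is Fredholm of index $0$ since $D_0$ is invertible. So the kernels of $D_A$ in $\cH_m^+$ and $\cH_m^-$ have equal dimension.

\begin{lem}\label{rank:lem}
Let $A\in\cA_*$ and let $\psi_\pm\in\cH_m^\pm$ be non-zero elements of $\Ker D_A$. Then the real-linear map $\cA_*\to\C$, $a\mapsto\ipd{\psi_-}{\sigma(a)\psi_+}$, is surjective.
\end{lem}

\begin{proof}
Suppose not. After multiplying $\psi_-$ by a phase, the real part of the map vanishes on $\cA_*$. As a functional on $\cA$ the map is invariant under $G$ and $R$, so by averaging its real part vanishes on all of $\cA$. Thus $\psi_-$ is real-orthogonal at each point to $\sigma(a)\psi_+$ for every tangent vector $a$.

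Where $\psi_+\ne0$ these vectors span the real orthogonal complement of $i\psi_+$. So there $\psi_-=if\psi_+$ with $f$ real. As both spinors lie in $\Ker D_A$ we get $\sigma(df)\psi_+=0$, and $f$ is locally constant. By unique continuation for Dirac operators, $\psi_-$ is a constant multiple of $\psi_+$ on $\Sp$. This is impossible since they are orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mirror:thm}]
For $k\ge1$ let $\mathcal Z_{m,k}$ be the set of $A\in\cA_*$ for which $D_A$ has a $k$-dimensional kernel in $\cH_m^+$. Near $A_0\in\mathcal Z_{m,k}$ form the Schur complement of $D_A:\cH_m^+\to\cH_m^-$ with respect to the kernel and cokernel at $A_0$. This is a smooth $k\times k$ matrix function of $A$ which vanishes on $\mathcal Z_{m,k}$. Any one of its entries $f$ has differential $a\mapsto-\ipd{\psi_-}{\sigma(a)\psi_+}$ at $A_0$, with $\psi_\pm$ as in Lemma \ref{rank:lem}. So there are $a_1,a_2\in\cA_*$ and a neighbourhood $\mathcal O$ of $A_0$ on which $df$ maps the span of $a_1$ and $a_2$ onto $\C$.

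For any $A\in\cA_*$, the set of $(t,y)\in(0,\infty)\times\R^2$ with
\[
t(A+y_1a_1+y_2a_2)\in\mathcal O\cap f^{-1}(0)
\]
is then a one-dimensional manifold. Its projection to $\R^2$ is null. Hence the potentials with a positive multiple in $\mathcal O\cap f^{-1}(0)$ form a shy $F_\sigma$ set. Countably many such neighbourhoods cover all the $\mathcal Z_{m,k}$, so almost every $A\in\cA_*$ has $\cN_B\equiv0$.

For the second claim let $\theta$ be the angle about the axis. Take $A_1=\Psi_1\,d\theta+\alpha$, where the function $\Psi_1\not\equiv0$ and the $1$-form $\alpha$ live on the meridian half-plane and have compact support in its interior, within $\{x_3>0\}$. Choose a smooth $\varphi:\R\to[0,1]$ which vanishes near $0$ but not on the whole range of $\Psi_1$. An integration by parts gives
\[
\int\varphi(\Psi_1)\,A_1\wedge dA_1=\pm2\pi\int\bigl(2\varphi(\Psi_1)+\Psi_1\varphi'(\Psi_1)\bigr)\,\alpha\wedge d\Psi_1,
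\]
the second integral being over the half-plane. This is non-zero for a suitable $\alpha$.

For $A\in\cA_*$ near $A_1+R^*A_1$ the flux function $\Psi$ is small on the mirror. So $\sgn(x_3)\varphi(\Psi)$ is constant along field lines, and
\[
\Lambda(B)\ge\Bigl\lvert\int\sgn(x_3)\,\varphi(\Psi)\,A\wedge dA\Bigr\rvert.
\]
The right hand side is continuous in $A$ and equals $2\abs{\int\varphi(\Psi_1)A_1\wedge dA_1}>0$ at $A_1+R^*A_1$. So $\Lambda>0$ on an open set. Since shy sets have empty interior, this open set contains potentials with $\cN_B\equiv0$.
\end{proof}

\section{Strong field estimates on $\Sp$}\label{est:sec}

It remains to prove Lemma \ref{est:lem}. For a constant field $b$ on $\R^3$, the number of states per unit volume of $\cD_b^2$ below $W\ge0$ is
\begin{equation}\label{landau:eq}
\nu(b,W)=\frac{\abs b}{2\pi^2}\sum_{k\in\Z}\bigl(W-2\abs k\abs b\bigr)_+^{1/2}\le\frac1{2\pi^2}\bigl(\abs bW^{1/2}+W^{3/2}\bigr),
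\end{equation}
extended by continuity to $b=0$. Estimates like (ii) and (iii) go back to Colin de Verdi\`ere \cite{C}.

\begin{proof}[Proof of Lemma \ref{est:lem}(i)]
Choose a smooth vector field $n$ with $\abs n\le1$ and $n\cdot B\ge\abs B-\epsilon/2$. In an oriented orthonormal frame put $q=i\sum_{j,k,l}\epsilon_{jkl}\,n_j\ipd{\nabla^t_k\psi}{\nabla^t_l\psi}$, using the pointwise inner product. Then $\abs q\le\abs{\nabla^t\psi}^2$. Integrate $q$ by parts and use that the curvature of $\nabla^t$ is $-it\,dA+O(1)$. This gives
\[
\norm{\nabla^t\psi}^2\ge t\int n\cdot B\,\abs\psi^2-C\norm\psi\norm{\nabla^t\psi}-C\norm\psi^2.
\]
Inserting \eqref{lich:eq} and \eqref{grad:eq} we obtain
\[
t\ipd\psi{Q\psi}\le2\norm{D_t\psi}^2+\bigl(\tfrac12\epsilon t+C\sqrt t\bigr)\norm\psi^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{est:lem}(ii)]
Put $\ell=t^{-1/3}$. Take functions $\chi_j$ with $\sum\chi_j^2=1$ and $\abs{d\chi_j}\le C/\ell$, supported in $O(\ell^{-3})$ balls of radius $\ell$ with bounded overlap. Project the $j$th ball stereographically from the antipode of its centre, and set $U_j\psi=\Omega\chi_j\psi\in L^2(\R^3,\C^2)$. On this ball $tA$ differs by $O(t\ell^2)$ from its first order Taylor polynomial, which generates a constant field $b_j$ with $\abs{b_j}\le Ct$. Since $\ell^{-1}=t\ell^2=t^{1/3}$, conformal covariance gives
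\[
\sum_j\norm{U_j\psi}^2\ge c\norm\psi^2,\qquad\sum_j\norm{\cD_{b_j}U_j\psi}^2\le C\bigl(\norm{D_t\psi}^2+t^{2/3}\norm\psi^2\bigr).
\]
Let $u\ge t^{1/3}$ and let $P_j$ be the spectral projection of $\cD_{b_j}$ on $[-Mu,Mu]$. If the constant $M$ is large, every normalised eigenfunction of $D_t$ with eigenvalue in $[-u,u]$ satisfies $\sum_j\norm{P_jU_j\psi}^2\ge c/2$. Summing over these eigenfunctions and using the Hilbert-Schmidt norm,
\[
\cn_t(u)\le C\sum_j\norm{P_jU_j}_{\mathrm{HS}}^2\le C\sum_j\ell^3\,\nu(b_j,M^2u^2)\le C(tu+u^3).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{est:lem}(iii) and (iv)]
Write $H=D_t/\sqrt t$. We use two results of Savale \cite[Propositions 3.1 and 3.2]{Sa}. The first is the bound
\[
\abs{e^{-sH^2}(x,y)}\le C(t/s)^{3/2}\exp\bigl(Cs-c\,t\,d(x,y)^2/s\bigr).
\]
The second compares the heat kernel with Mehler's kernel. For fixed $s>0$ it gives, uniformly in $x$, the case $W=0$ of
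\begin{equation}\label{heat:eq}
\lim_{t\to\infty}t^{-3/2}e^{-s(H^2-W)}(x,x)=(4\pi s)^{-3/2}\,\frac{s\abs{B(x)}}{\sinh s\abs{B(x)}}\;e^{s\sigma(B(x))+sW(x)}.
\end{equation}
A Gaussian bound of the same form holds for $H^2-W$, by the Dyson series. Comparing $W$ with the constant $W(x)$ in Duhamel's formula then produces an error $O(t^{-1/2})$ in \eqref{heat:eq}. So \eqref{heat:eq} holds for every smooth $W$.

The matrix trace of the right hand side of \eqref{heat:eq} is
\[
\frac{\abs B}{4\pi^2}\sum_{k\in\Z}\int_\R e^{-s(\xi^2+2\abs k\abs B-W)}\,d\xi.
\]
This is the Laplace transform of the measure with distribution function $E\mapsto\nu(B,(W+E)_+)$. By the continuity theorem for Laplace transforms, $t^{-3/2}\mathsf m_t(W)\to\int\nu(B,W)$. Now (iii) follows from \eqref{landau:eq}.

For (iv) take $W=0$. The matrix trace of $\sigma(A)e^{s\sigma(B)}$ is $2(A\cdot B)\sinh(s\abs B)/\abs B$, so \eqref{heat:eq} gives
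\[
\lim_{t\to\infty}t^{-3/2}\Tr\bigl(fVe^{-sH^2}\bigr)=\frac1{4\pi^2}\sqrt{\frac\pi s}\,\int f\,A\cdot B.
\]
This is the claim for $g(\xi)=e^{-s\xi^2}$. For even $g\in C_c(\R)$, approximate $g(\xi)e^{\xi^2}$ uniformly by polynomials in $e^{-\xi^2}$. The resulting error is controlled by $\Tr e^{-H^2}=O(t^{3/2})$.
\end{proof}

\end{document}
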